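\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\GA}{\mathbb A}
\newcommand{\ee}{\mathbf e}
\newcommand{\oo}{\mathbf o}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bj}{\mathbf j}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
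\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Simple Lie groups and the pentagon equation]{Simple Lie groups and
finite unitary solutions of the pentagon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinite family of unitary fusion categories is attached to each complex
simple Lie group, including those of types $B$, $C$, $F_4$ and $G_2$. The
simple objects are indexed by an extension of the Weyl group by a finite torus.
The fusion rules are those of the Yokonuma--Hecke algebra of a Chevalley group,
with a real quadratic unit in place of the order of the field. Thus each simple
Lie group gives a new kind of finite unitary topological field theory.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal C$ be a fusion category. Its associativity constraint is a finite
collection of matrices which solves the \emph{pentagon equation}. If
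$\mathcal C$ is unitary, this solution defines a unitary three-dimensional
topological field theory \cite{TV,BW}, and with it representations of mapping
class groups.

Kashaev and Reshetikhin \cite{KR} found a solution of the pentagon equation for
each complex simple Lie group, after an Abelian extension, as a first step
towards topological field theories for these groups. Their solution is a
birational map. It acts on an infinite dimensional space of functions and it is
defined only generically. The structure which they recover from such a map is
only ``almost a group''.

Here we construct, for each complex simple Lie group $G$, solutions which are
finite dimensional, unitary and defined everywhere. Let $W$ be the Weyl group
and $Q^\vee$ the coroot lattice of $G$. Let $\nu$ be a sufficiently large
multiple of $96$ and put $T=Q^\vee/\nu Q^\vee$. We prove that there is a unitary
fusion category with simple objects $X_n$, $n\in T\rtimes W$, such that
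\begin{equation}\label{fusion}
\begin{gathered}
X_h\otimes X_n=X_{hn},\quad X_n\otimes X_h=X_{nh},\quad
X_s\otimes X_w=X_{sw}\ \text{ if }sw>w,\\
X_s\otimes X_s=X_{(\nu/2)\alpha_s^\vee}\oplus
\bigoplus_{u\in\ZZ/\nu}X_{(u\alpha_s^\vee)s}
\end{gathered}
\end{equation}
for $h\in T$, $w\in W$ and simple reflections $s$. Up to normalization these are
the rules of Yokonuma's algebra \cite{Yo} of a Chevalley group, with the
multiplicative group of the field replaced by $\ZZ/\nu$. The order of the field
is replaced by $\delta^2$, where $\delta^2=1+\nu\delta$.

In rank one these are variants of the quadratic categories of Izumi \cite{Iz}.
Infinite families of those were found recently by Radchenko and Wheeler
\cite{RW}, by Huang \cite{Hu}, and by Gannon, Schopieray and Yadav \cite{GSY}.
In higher rank the closest result is due to He and Liu \cite{HL}, who extended
the rank two results of \cite{Liu,IMP}. They construct one fusion category for
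each simply laced Dynkin diagram, generated by Fibonacci objects, and they prove
that Fibonacci objects cannot satisfy braid relations of length $4$ or $6$. See
also \cite{ML} on modular data of Lie type. The main point of the present paper
is that lengths $4$ and $6$ do occur, when the long and the short roots carry
the dilogarithms of two isogenous lattices. We know of no earlier complex fusion
categories of this kind for a group which is not simply laced.

The proof has two new steps. The first transfers any periodicity of a cluster
algebra with symmetrizers $1,2,3$ to an identity for the finite quantum
dilogarithms of \cite{RW}, valid on generic vectors. The second shows that a
braid relation which holds generically holds exactly, in the spirit of Weil's
theorem on birational group laws. Besides standard facts on cluster algebras, we
use two results of Radchenko and Wheeler, stated in Proposition~\ref{prop:RW}.

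Section~\ref{sec:1} treats rank one. The generic identities are proved in
Section~\ref{sec:2} and applied to the big Bruhat cell in Section~\ref{sec:3}.
The categories are constructed in Section~\ref{sec:4}.

\section{Finite quantum dilogarithms and the pentagon equation}\label{sec:1}

\subsection{The function $E$}
Throughout, $\ee(z)=e^{2\pi iz}$, $\nu$ is a positive multiple of $96$, and
\begin{gather*}
A=\ZZ/\nu,\quad o=\nu/2,\quad \chi(a)=(-1)^a,\\
\delta=\nu/2+\sqrt{1+\nu^2/4},\quad \eps=\delta^2=1+\nu\delta .
\end{gather*}
Put $n_0=\nu^2/8$. The first of the equations
\begin{equation}\label{tau}
\delta=(\nu/2+1+n_0)+n_0\tau,\qquad \delta\tau=-n_0+(\nu/2-1-n_0)\tau
\end{equation}
defines $\tau$, and the second follows. For $d\in\{1,2,3\}$ put $\tau_d=d\tau$
and $L_d=\ZZ+\ZZ\tau_d$, so that $\delta L_d=L_d$. Multiplication by $\eps$ on
$L_d$ is given by a matrix $\gamma\in SL_2(\ZZ)$ of trace $\nu^2+2$, congruent to
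$1$ modulo $\nu$. It fixes $\tau_d$, and its lower row $(c,c')$ satisfies
$c\tau_d+c'=\eps$ and $c=\nu n_0/d>0$. The multiplier of Dedekind's function
$\eta$ at $\gamma$ is the Jacobi symbol $(c/c')$, which is $1$ by reciprocity.

Consider the group
\[
\GA_d=\{\xi=(z,\tilde z)\in(\CC/\ZZ)^2\mid \eps\tilde z-z\in L_d\}.
\]
Writing $\eps\tilde z-z=j+j'\tau_d$, we define functions on it by
\[
\lambda(\xi)=c\tilde z-j',\qquad
\la\xi\ra=\ee\left(\tfrac12c\eps\tilde z^2-j'z-\tfrac12j'^2\tau_d\right).
\]
The homomorphism $\lambda$ identifies $\GA_d$ with the product of $\CC$ and a
finite group. The elements $\omega=(\tau_d,0)$ and $\tilde\omega=(0,\tau_d)$ have
$\lambda=1$ and $\lambda=-1/\eps$, and generate a dense subgroup of
$\lambda^{-1}(\mathbb R)$. The bicharacter
$\la\xi;\xi'\ra=\la\xi+\xi'\ra/\la\xi\ra\la\xi'\ra$ is therefore determined by
\[
\la\omega;\xi\ra=\ee(z),\qquad \la\tilde\omega;\xi\ra=\ee(-\tilde z).
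\]
It makes the subgroup $\RE\lambda=0$ Pontryagin self-dual.

The modular quantum dilogarithm $\Psi=\Psi_d$ is the meromorphic function on
$\GA_d$ obtained by continuing
\[
\frac{(-\ee(z+\tau_d/2);\ee(\tau_d))_\infty}
{(-\ee(\tilde z+\gamma\tau_d/2);\ee(\gamma\tau_d))_\infty}
\]
from $\IM\tau_d>0$, with $\eps$ read as $c\tau_d+c'$. It is a product of $c$
copies of Faddeev's function and has the following properties
\cite[\S2.2]{RW}. Here $q^{1/2}=\ee(\tau_d/2)$.
\begin{itemize}
\item[(a)] $\Psi(\xi+\omega)=\Psi(\xi)/(1+q^{1/2}\ee(z))$ and
$\Psi(\xi+\tilde\omega)=(1+q^{1/2}\ee(\tilde z))\Psi(\xi)$.
\item[(b)] The zeros and poles are simple, have real $\lambda$, and have
$z\ne\tilde z$. The poles satisfy $\lambda\ge(1+1/\eps)/2$ and the zeros
$\lambda\le-(1+1/\eps)/2$.
\item[(c)] $\Psi\to1$ as $\IM\lambda\to+\infty$ with $\RE\lambda$ bounded, and
$\Psi(\xi)\Psi(-\xi)=\la\xi\ra^{-1}$.
\end{itemize}
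The last formula is Jacobi's triple product identity. There is no constant in it
because $\gamma\equiv1\bmod 96$ fixes $\theta_3/\eta$.

The diagonal $Z=\{z=\tilde z\}$ consists of the points
$z=(a_1+a_2\tau_d)/\nu$ with $a_1,a_2\in\ZZ$. Thus $Z/\ZZ(\omega+\tilde\omega)=A^2$.
At such a point $j+j'\tau_d=\delta(a_1+a_2\tau_d)$, and the Gaussian equals
$\ee(jj'/2+(a_2j-a_1j')/2\nu)$. By \eqref{tau} this is
\[
\la\ba\ra=\zeta^{a_1a_2},\qquad \zeta=-\ee(1/\nu),\quad \ba=(a_1,a_2).
\]
Note that $\zeta$ is a primitive $\nu$-th root of unity, the same for all $d$.
By (a), $\Psi$ descends to a function $E(\ba)=E_d(\ba)$ away from the point
$\oo=(o,o)$. We put $E(\oo)=\kappa$, where $\kappa=\delta$.

\begin{proposition}[Radchenko--Wheeler]\label{prop:RW}
(A) We have $E(\ba)E(-\ba)=\la\ba\ra^{-1}$ for $\ba\ne\oo$, and
\begin{gather}
\nu^{-1}\sum_{\ba}\la\ba;\bj\ra E(\ba)=\la\bj\ra E(\oo-\bj),\label{fourier}\\
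\begin{aligned}
&\nu^{-2}\sum_{\bj,\bj'}
\frac{E(\bj)E(\bj')\la\bj;\bj'\ra}{\la\bj;\ba\ra\la\bj';\bb\ra}\\
&\qquad=\la\ba\ra\la\bb\ra\la\oo;\ba+\bb\ra E(\ba)E(\bb)E(\oo-\ba-\bb)
+\nu(1-\kappa^2)\one_{\ba=\bb=\oo}.
\end{aligned}\label{five}
\end{gather}

(B) If an automorphism of $\CC$ sends $\delta$ to $-1/\delta$, then it sends
$E(\ba)$, $\ba\ne\oo$, to a number of absolute value one.
\end{proposition}
\begin{proof}
In the notation of \cite{RW}, $F^+(u)=E(u+\oo)$ and
$\la u\ra_\gamma=\la u+\oo\ra$. Theorem~2 of \cite{RW} states that
$F^+(u)F^-(-u)=\la u\ra_\gamma^{-1}$, with $F^+=F^-$ away from $0$, and that
\[
\frac1\nu\sum_x\la x;u\ra F^+(x)=\frac1{F^-(u)},\qquad
\frac1\nu\sum_x\la x;u\ra\frac{F^+(x)}{F^-(x+v)}=\frac{F^+(u+v)}{F^-(u)F^-(v)} .
\]
The last formula excludes $u=v=0$, where the left side exceeds the right by
$\nu(1-\kappa^2)$. The first sum gives \eqref{fourier}. For \eqref{five}, sum
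over $\bj'$ by \eqref{fourier} and use the second sum with $u=\oo-\ba$,
$v=\oo-\bb$. Part (B) is a consequence of the rank one Stark conjecture for real
quadratic fields, proved by Radchenko and Wheeler. We use it as stated in
\cite[\S1.2]{GRW}.
\end{proof}

We fix an automorphism as in (B). From now on, except in the proof of
Theorem~\ref{thm:generic}, the letters $E$, $\zeta$, $\kappa$ denote the images
under it. The number $\delta$ keeps its meaning, so $\kappa=-1/\delta$. Put
$\beta=\sqrt{1-\kappa^2}$ and note that $\beta^2/\nu=-\kappa$. Define
\[
K(x,y)=\nu^{-1}\sum_{b\in A}E(x-y,b)\zeta^{bx},\qquad x,y\in A .
\]

\begin{lemma}\label{le:K}
The following relations hold:
\begin{gather}
\sum_gK(e+g-f,e+g)K(g+k+f,g+k)
=\one_{k=e-f}-\one_{f=o}\,\beta^2\chi(e+k)/\nu,\label{K1}\\
K(x,y)=\chi(x)K(y-x+o,-x)=\chi(y)K(-y,x-y+o),\label{K2}\\
\begin{aligned}
&K(f+k-l,f+k-e)K(e+i-l,e+i-k)=\one_{f=i=o}\,\beta^2\chi(e+k)/\nu\\
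&\qquad+\sum_gK(e+g-f,e+g)K(f+i-g-l,f+i)K(g+k-i,g+k).
\end{aligned}\label{K3}
\end{gather}
\end{lemma}
\begin{proof}
Eqn~\eqref{K1} is the formula for $E(\ba)E(-\ba)$. Substituting \eqref{fourier}
in the definition of $K$ gives the first equality in \eqref{K2}, and iterating
it gives the second. Multiply \eqref{K3} by $\zeta^{-be-b'k}$ and sum over $e$
and $k$. Do the sum over $g$ with the first equality in \eqref{K2}. The two sides
become those of \eqref{five} for $\ba=(-f,b)$, $\bb=(-i,b')$, multiplied by
$\zeta^{-(b+b')l}$.
\end{proof}

\subsection{Categories of rank one}
Let $T$ be a finite Abelian group with an embedding $u\mapsto u^\vee$ of $A$ and a
homomorphism $\alpha\colon T\to A$ such that $\alpha(u^\vee)=2u$. Put
$s(h)=h-\alpha(h)^\vee$. We consider simple objects $h$ and $hX$, $h\in T$. The
elements of $T$ multiply by the group law and satisfy $hX=Xs(h)$ strictly. The
object $XX$ is the orthogonal sum of the images of isometries
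\[
Y_u\colon u^\vee X\to XX\quad(u\in A),\qquad C\colon o^\vee\to XX,
\]
subject to
\begin{equation}\label{slide}
Y_u\otimes h=h\otimes Y_{u-\alpha(h)},\qquad
C\otimes h=\chi(\alpha(h))\,h\otimes C .
\end{equation}
These rules reduce all associators to that of $XXX$. The space
$\Hom(l^\vee X,XXX)$ has two bases,
\[
|e\ra=(Y_e\otimes X)(e^\vee\otimes Y_{l-e})\quad\text{and}\quad
|f\ra'=(X\otimes Y_f)((-f)^\vee\otimes Y_{l+f}),
\]
completed for $l=o$ by $|c\ra=C\otimes X$ and $|c\ra'=X\otimes C$. We set
\begin{equation}\label{F}
\begin{gathered}
|e\ra=\sum_fK(e+f-l,e+f)|f\ra'+\one_{l=o}\,\beta\nu^{-1/2}\chi(e)|c\ra',\\
|c\ra=\beta\nu^{-1/2}\sum_f\chi(f)|f\ra'-\kappa|c\ra',\\
(Y_u\otimes X)(u^\vee\otimes C)=(X\otimes Y_{-u})(u^\vee\otimes C).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:rank1}
These formulae define a unitary fusion category, in which $X$ has dimension
$\delta$.
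\end{proposition}
\begin{proof}
After a Fourier transform in $e$ and $f$, the matrix \eqref{F} is diagonal with
entries of absolute value one, except for one block
$\left(\begin{smallmatrix}\kappa&\beta\\ \beta&-\kappa\end{smallmatrix}\right)$.
So it is unitary. Moving $h$ through \eqref{F} by \eqref{slide} replaces $e,f$ by
$e+\alpha(h),f-\alpha(h)$ and multiplies $C$ by $\chi(\alpha(h))$. This preserves
\eqref{F}. Hence only the pentagon for $XXXX$ has to be checked, and we may take
$T=A$.

For $(aX)(bX)(cX)$, with intermediate objects $eX$, $fX$ and total object $lX$,
the kernel in \eqref{F} becomes $K(e+f-b-l,e+f-a-c)$. The signs become
$\chi(e+a+b)$ and $\chi(f+b+c)$, and the last line becomes $e+f=a+c$. Label the
subproducts $12$, $123$, $23$, $234$, $34$ of $XXXX$ by $e,f,g,i,k$. Write
$c_{12}$, $c_{123}$, etc.\ for the vectors in which that subproduct ends with
$C$. Let $P$ and $Q$ be the two-step and the three-step maps from $((12)3)4$ to
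$1(2(34))$.

If the total object is in $T$, then $f$ is fixed, and $P$ sends $e$ to $k=e-f$
and $c_{12}$ to $c_{34}$. The equality $P=Q$ is then \eqref{K1}, together with the
fact that the above block has square one.

Let the total object be $lX$. The entries of $P$ and $Q$ from $(e,f)$ to $(i,k)$
are the two sides of \eqref{K3}. Next,
\begin{align*}
Pc_{123}&=-\kappa c_{34}+\tfrac{\beta^2}\nu c_{234}
+\tfrac\beta{\sqrt\nu}\sum_{i,k}\chi(k)K(i+o,l+o+i-k)|i,k\ra,\\
Qc_{123}&=\tfrac{\beta^2}\nu c_{34}-\kappa c_{234}
+\tfrac\beta{\sqrt\nu}\sum_{i,k}\chi(i+l)K(k-i-l+o,k-l+o)|i,k\ra .
\end{align*}
These agree by \eqref{K2}. The entries from $(e,f)$ to $c_{234}$ are the same two
coefficients with $(i,k)$ replaced by $(f,e)$. The entries from $c_{12}$ to
$c_{234}$ are $-\kappa$ and $\beta^2/\nu$, which are equal and nonzero. So the
unitary matrices $P$ and $Q$ can differ only in the row $c_{34}$ and the column
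$c_{12}$. Orthogonality to the column $c_{123}$ determines that row outside the
column $c_{12}$. Orthogonality to the row $c_{234}$ then determines that column.
Thus $P=Q$. Finally, $\kappa\neq0$ shows that $X$ is rigid, of dimension
$1/|\kappa|$.
\end{proof}

\section{Mutations and generic identities}\label{sec:2}

Let $B=(b_{lk})$, $l\in J$, $k\in J_0\subset J$, be an integer matrix such that
$d_kb_{kl}=-d_lb_{lk}$ for $k,l\in J_0$, where $d_k\in\{1,2,3\}$. For $a\in A^J$
and $k\in J_0$ put
\[
M_\pm=\sum_l[\pm b_{lk}]_+a_l,\qquad p_k=M_+-M_- .
\]
The \emph{finite mutation} $\mu_k$ is the operator on $\CC[A^J]$ which replaces
$a_k$ by $a_k'$ with the kernel
\[
K_{d_k}(a_k+a_k'-M_+,\ a_k+a_k'-M_-).
\]
Let $S_k$ be the shift of $a_k$ by one in the argument of a function. The
operators $W_k(\ba)=S_k^{a_1}\zeta^{a_2p_k}$ represent $A^2$. We write them as
$\la\ba;\Phi_k\ra$, where $\Phi_k$ has spectrum in $A^2$. Call a vector
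\emph{regular for $k$} if it has no component with $\Phi_k=\oo$. On such vectors,
and for either sign $\sigma$,
\begin{equation}\label{mu}
\mu_k\ \text{ is }\ E(\sigma\Phi_k)^{-\sigma}\ \text{ followed by the
substitution }\ a_k+a_k'=M_{-\sigma}.
\end{equation}
This is checked on the functions $\zeta^{ba_k}$.

\begin{theorem}\label{thm:generic}
Suppose that the mutations at $k_0,\dots,k_{N-1}$ return the initial cluster of
the cluster algebra of $B$ to itself, up to a permutation. Let
$\psi_{i+1}=\mu_{k_i}\psi_i$, and assume that each $\psi_i$ is regular for $k_i$.
Then $\psi_N=\psi_0$, up to the same permutation.
\end{theorem}

The proof takes the rest of this section. The statement is invariant under
automorphisms of $\CC$, so we work with the original values of $\Psi$. The idea
is to realize the finite space as a cohomology group of a quantum torus.

\subsection{Reduction}
At step $i$ take for $\sigma$ the sign $\sigma_i$ of the $c$-vector \cite{GHKK}.
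Periodicity does not depend on coefficients \cite{Na}, and it passes to the
quantum cluster algebra \cite[Theorem~6.1]{BZ}. The substitutions in \eqref{mu}
compute the leading monomials of the cluster variables, so they compose to the
given permutation.

An integer $j$ with $d_k\mid jd_l$ defines a homomorphism
$\GA_{d_l}\to\GA_{d_k}$. Its adjoint for the bicharacters is $jd_l/d_k$, and on
$A^2$ it acts by $(a_1,a_2)\mapsto(ja_1,jd_la_2/d_k)$. In this notation
\begin{equation}\label{comm}
W_k(\ba)W_l(\ba')=\la\ba';b_{kl}\ba\ra\,W_l(\ba')W_k(\ba),
\end{equation}
and the substitution at $k$ turns these operators into
\begin{equation}\label{rec}
W_k'(\ba)=W_k(-\ba),\qquad
W_l'(\ba)=\la\ba\ra^{r}\,W_l(\ba)W_k([-\sigma b_{lk}]_+\ba).
\end{equation}
Here $r$ is the integer which makes $W_l'$ a representation. So the theorem says
that the product of the operators $E(\sigma_i\Phi_{k_i})^{-\sigma_i}$ fixes the
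vectors which are regular at each step. This is a statement about the semisimple
algebra defined by \eqref{comm}. It is enough to prove it in one faithful module.

\subsection{A bimodule over the quantum torus}
Let $\cS$ be the nuclear Fr\'echet space of holomorphic functions on
$\prod_{k\in J_0}\GA_{d_k}$ which decay faster than any exponential of
$|\IM\lambda|$, uniformly for bounded $\RE\lambda$. Restriction to $\RE\lambda=0$
gives $\cS\subset L^2\subset\cS'$. For $\xi\in\GA_{d_k}$, let $W_k(\xi)$ now be
the translation by $\xi$ in the $k$-th variable, times multiplication by
$\prod_l\la\xi;[b_{lk}]_+\xi_l\ra$. These operators satisfy \eqref{comm}.

Let $\cT$ be the quantum torus of the initial seed with principal coefficients,
with parameter $\ee(\tau)$. It is generated by commuting cluster variables $x_k$
and by the monomials $\hat y_k$. It acts on $\cS$ on both sides:
\[
x_k\psi=\ee(z_k)\psi,\quad \hat y_k\psi=W_k(\omega)\psi,\qquad
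\psi x_k=\ee(\tilde z_k)\psi,\quad \psi\hat y_k=W_k(\tilde\omega)^{-1}\psi .
\]
We identify the torus of the $i$-th seed with $\cT$ by the substitutions of
\eqref{mu} and by \eqref{rec}. Write $\pi_i(v)\in\cT$ for the Laurent expansion of
$v$ in that seed \cite{BZ}.

Each step has a \emph{normal form}. Put $k=k_i$ and $\sigma=\sigma_i$. After a
linear change of variables, the cluster variables of the $i$-th seed are again
the $\ee(z_l)$. Then $W_k(\xi)$ is a translation in the $k$-th variable times a
character. Conjugation by a Gaussian removes the character, and a Fourier
transform in that variable turns $W_k(\sigma\xi)$ into multiplication by
$\la\xi;\xi_k\ra$. These operations preserve $\cS$ and $L^2$, and take monomials to
monomials. After them $\cT=\cT_1\otimes\cT'$, where $\cT_1$ is generated by
$U=\ee(z_k)=\hat y_k^{\sigma}$ and the translation $V$ by $\omega$. The variable
$x_k$ is $V^{-\sigma}$, and the other variables of the seed commute with $U$.

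Let $P_i$ be multiplication by $\Psi(\xi_k)^\sigma$ in the normal form. By (b)
and (c) it is bounded and invertible on $L^2$. By (a), on meromorphic functions,
\begin{equation}\label{Ad}
\pi_i(v)=P_i\pi_{i+1}(v)P_i^{-1}
\end{equation}
for the left action and for the right action. This is the decomposition of a
quantum mutation due to Fock and Goncharov \cite{FG}.

Let $\cA\subset\cT$ be generated by the initial cluster variables, the frozen
variables, and the inverses of the frozen variables. The next lemma is a version
of the operator identities of \cite{FG,KN}.

\begin{lemma}\label{le:Laurent}
The map $j_i=P_0\cdots P_{i-1}\colon\cS\to\cS'$ is a map of $\cA$-bimodules, when
$\cA$ acts on the source through $\pi_i$. Moreover, $j_N=1$.
\end{lemma}
\begin{proof}
Put $\iota_u=P_u\cdots P_{i-1}$. We show by descending induction on $u$ that
\[
\iota_u(\pi_i(v)\psi)=\pi_u(v)\,\iota_u(\psi)\quad\text{in }\cS'
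\]
for every variable $v$ of the $u$-th seed, and similarly on the right. Monomials
act on $L^2$ by normal operators with core $\cS$, so such an identity is also an
operator identity.

Let $v$ belong to the $u$-th seed. The identity with $u+1$ in place of $u$ holds
for $v$. This is the hypothesis if $v$ is not mutated. Otherwise it follows from
the exchange relation, since the variable replacing $v$ acts invertibly on
$\cS'$. It remains to move the identity past $P_u$, which we do in the normal
form.

For $\varphi\in\cS$, the function $P_u\varphi$ is holomorphic and rapidly
decreasing in the strip $|\RE\lambda_k|<(1+1/\eps)/2$. Approximating it by
convolutions with Gaussians, we may use it as a test function for any operator
which shifts $\lambda_k$ by at most $1/\eps$. By \eqref{Ad} this settles the
variables which are not mutated, and also the right action of $v=x_k$.

Applying the latter repeatedly, we see that $\iota_u\psi$ is in the domain of all
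powers of the right action of $x_k$. The modulus of the left action is the
$\eps$-th power of the modulus of the right action. Hence $\iota_u\psi$ is in the
domain of $V^{-\sigma}$. By (b), $P_u^{-1}\varphi$ is holomorphic for
$\sigma\RE\lambda_k\ge0$, so it is in the domain of the transposed operator
$V^\sigma$. Testing on it gives
\[
P_u^{-1}V^{-\sigma}\iota_u\psi=\pi_{u+1}(v)\,\iota_{u+1}\psi
=\iota_{u+1}(\pi_i(v)\psi),
\]
which completes the induction.

By periodicity $\pi_N=\pi_0$, so the bounded operator $j_N$ commutes with both
actions of $\cT$. By Fuglede's theorem it commutes with all multiplications and
translations, and is a scalar. Conjugate it by unitary multiplications which
scale every $|\hat y_k|$ to zero. The arguments of all the $P_i$ are monomials in
the $\hat y_k$ with nonnegative exponents. By (c) each $P_i$ tends strongly to
$1$. So the scalar is $1$.
\end{proof}

\subsection{Cohomology}
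Put $r=|J_0|$. The Hochschild cohomology $H^*(\cT,\cS)$ is the cohomology of the
group $\ZZ^{2r}$ of monomials, acting on $\cS$ by conjugation.

Let first $r=1$. The two generators act by multiplication by
$t=\ee(z-\tilde z)$ and by translation by $\omega+\tilde\omega$. The sequence
\[
0\to\cS\xrightarrow{\,t-1\,}\cS\to\CC^Z\to0
\]
is exact. For surjectivity, note that functions in $\cS$ take arbitrary values on
any discrete set with real $\lambda$. This is Mittag-Leffler's argument, with the
convergence factors $\exp((\lambda-\lambda_j)^2\pm R_j(\lambda-\lambda_j))$.
Therefore the only cohomology is $H^1=\CC^{A^2}$, the periodic functions on $Z$.
The class of such a function $v$ is represented by the derivation
\begin{equation}\label{der}
a\mapsto a\psi-\psi a,\qquad \psi=\psi_0/(t-1),\quad \psi_0\in\cS,\quad
\psi_0|_Z=v .
\end{equation}
Integration pairs $\cS$ with a second copy of $\cS$, on which the first generator
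acts by $t^{-1}$. The cup product of two classes \eqref{der} is the integral of
$(1-t^{-1})\psi\psi'$ around a strip of one period. By the residue theorem it is
a nonzero multiple of $\sum_{A^2}vv'$. This pairing factors through
$H^1(\cT,\cS')$, so $H^1(\cT,\cS)$ injects into that group.

For any $r$, the K\"unneth formula for nuclear Fr\'echet complexes gives
\[
H:=H^r(\cT,\cS)=(\CC^{A^2})^{\otimes r}.
\]
The pairing is the product pairing, so $H$ injects into $H^r(\cT,\cS')$. The
latter group equals $H^r(\cA,\cS')$, because $\cT$ is an Ore localization of
$\cA$.

The operators $W_k(\xi)$, $\xi\in Z$, commute with the action of $\ZZ^{2r}$, and
$W_k(\omega+\tilde\omega)$ belongs to that action. So they induce operators
$W_k(\ba)$ on $H$, which satisfy \eqref{comm} and \eqref{rec}. They contain
independent translations, so $H$ is a faithful module. In the normal form of step
$i$, the operator $\sigma\Phi_k$ is the argument of the first tensor factor.

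By Lemma~\ref{le:Laurent}, $j_i$ and $\pi_i$ induce maps
$J_i\colon H\to H^r(\cA,\cS')$, and $J_N=J_0$ is injective. It now suffices to show
that
\begin{equation}\label{step}
J_{i+1}(v)=J_i\bigl(E(\sigma\Phi_k)^\sigma v\bigr)\quad\text{for $v$ regular for
$k=k_i$}.
\end{equation}
In the normal form we may assume that $v=v_1\otimes v'$ with $v_1(\oo)=0$. Choose
$\psi_0$ in \eqref{der} for $v_1$ so that it vanishes at the poles of
$\Psi^\sigma$. These lie outside $Z$ by (b). Then $\Psi^\sigma\psi_0$ belongs to
$\cS$ and restricts to $E^\sigma v_1$. By \eqref{Ad}, $\pi_{i+1}(\cA)$ lies in
$\mathcal B\otimes\cT'$, where $\mathcal B=\cT_1\cap P_i^{-1}\cT_1P_i$. On
$\mathcal B$, the operator $P_i$ carries the derivation \eqref{der} of $\psi$ to
that of $\Psi^\sigma\psi$. Take the cup product with a cocycle for $v'$, restrict
to $\cA$, and apply $j_i$. The two sides of \eqref{step} are then represented by
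the same cocycle. This proves Theorem~\ref{thm:generic}.\qed

\section{The braid relation on the big cell}\label{sec:3}

\subsection{Left and right actions}
Let $G$ be simple and simply connected, and let $T=Q^\vee/\nu Q^\vee$. For a root
$\alpha$, let $d\in\{1,2,3\}$ be its squared length divided by that of a short
root. Let $\cN_\alpha$ be the category of Proposition~\ref{prop:rank1} for $T$,
$\alpha$, the embedding $u\mapsto u\alpha^\vee$ and the function $E_d$. Each
$w\in W$ gives an evident tensor equivalence $\cN_\alpha\to\cN_{w\alpha}$. We write
$\cN_s$ for $\cN_{\alpha_s}$.

Let $\cM$ be the category of finite dimensional Hilbert spaces graded by
$T\rtimes W$. For simple reflections $s$ and $r$, the decompositions into cosets
\[
\cM=\bigoplus_{sw>w}\cN_s\,w,\qquad \cM=\bigoplus_{wr>w}\cN_{w\alpha_r}\,w
\]
make $\cM$ a left $\cN_s$-module and a right $\cN_r$-module. The right action uses
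the equivalence $\cN_r\to\cN_{w\alpha_r}$.

We make these actions commute, one double coset at a time. Let $w$ be minimal in
$\la s\ra w\la r\ra$.
\begin{itemize}
\item If $w\alpha_r=\alpha_s$, we call the block \emph{tight} and take the regular
bimodule $\cN_s\,w$.
\item Otherwise we call it \emph{free} and take
$(\cN_s\boxtimes_T\cN_{w\alpha_r})\,w$.
\end{itemize}
Each $\cN_\alpha$ is free on $1$ and $X$ as a left and as a right module over $T$.
So a free block has the required left and right module structures. Its
commutation isomorphism only moves elements of $T$ by \eqref{slide}. In particular
it permutes the basis vectors which do not involve $C$. The action of $T$ on
either side, and its commutation with the other side, do not depend on the simple
reflection chosen.

This is the categorical form of the classical construction of a Hecke algebra by
commuting left and right actions. Such a structure is a biunitary connection in
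the sense of Ocneanu \cite{Oc}, and we have to prove that it is flat.

Fix a pair $I$ of simple reflections, with braid relation of length
$m\in\{2,3,4,6\}$. Let $w_0$ be the longest element of $W_I$, with reduced words
$\Delta_1$ and $\Delta_2$. Until the proof of Theorem~\ref{thm:main} we work in the
part $\cM_I$ of $\cM$ graded by $T\rtimes W_I$.

A word $x$ in the letters of $I$ and of $T$ acts on objects and morphisms on both
sides. We suppress the commutation isomorphisms and write $[x]=x\cdot1=1\cdot x$,
so that $[xy]=x\cdot[y]=[x]\cdot y$. A morphism of $\cN_s$, $s\in I$, acts by
natural transformations on both sides. Hence it satisfies the interchange law
with every morphism between the objects $[x]$.

Both $[\Delta_1]$ and $[\Delta_2]$ are canonically the simple object $w_0$. Let
$f\colon[\Delta_1]\to[\Delta_2]$ be the resulting unitary. The failure of the
interchange law for $f$ is
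\[
\Theta=(\Delta_2\cdot f)(f\cdot\Delta_1)-(f\cdot\Delta_2)(\Delta_1\cdot f)\colon
[\Delta_1\Delta_1]\to[\Delta_2\Delta_2].
\]
Give the simple object $hw$ the weight $\delta^{\ell(w)}$, and let $\Tr$ be the
corresponding trace on $\cM_I$. Below, $C_1,C_2,\dots$ are absolute constants.

\subsection{The generic identity}
\begin{proposition}\label{prop:generic}
We have $\delta^{-2m}\Tr(\Theta^*\Theta)\le C_1\|\Theta\|^2/\nu$.
\end{proposition}
\begin{proof}
Grow the word $\Delta_i\Delta_j$ from its middle, one letter at a time, on the left
or on the right. Each order of growth is a lattice path in an $m\times m$ square,
and gives a basis of $\bigoplus_n\Hom(n,[\Delta_i\Delta_j])$. A basis vector is a
sequence of simple objects $h_aw_a$. At each step $w_a$ goes up, stays (through
some $Y_u$), or goes down (through $C$). Moving the path across a cell changes the
basis by the commutation isomorphism.

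The map $\Delta_i\cdot f$ identifies the bases in which the right word is read
first, and $f\cdot\Delta_j$ identifies those in which the left word is read first.
So $\Theta$ vanishes on a vector exactly when this vector is fixed by a closed loop
of $4m^2$ moves, which sweeps the four squares $(i,j)$.

Call a basis vector \emph{generic} if it never goes down. It ends in $Tw_0$ and
has $m$ stays, to each of which we attach a coordinate in $A$. A stay at $w_0$
changes one coefficient $h^s$ of $h=\sum h^s\alpha_s^\vee$, and we take its new
value. The only other stay occurs when the two words meet in equal letters, and
we take its label $u$. Thus the generic vectors span a copy of $\CC[A^m]$.

A move permutes these coordinates, except when the cell is tight and its inner
corner is some $hw_0$. In that case let $s$ be the left letter and $r$ the other
element of $I$. Let $h'w_0$ be the outer corner. The coefficient $h^s$ at the
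corner between them is $e$ if the left step comes first, and $e'$ otherwise. By
\eqref{slide} and \eqref{F} the move has the kernel
\[
K(e+e'-M_+,e+e'-M_-),\qquad M_+=h^s+h'^s,\quad M_-=-\alpha_s(\alpha_r^\vee)h^r .
\]
It leaves the generic vectors only through the component $\Phi=\oo$. Away from that
component, the inverse move has $M_+$ and $M_-$ interchanged, by \eqref{K1}.

Each of $h^s$, $h^r$ is a coordinate or a nonnegative multiple of $u$. If the
subword has only just reached $w_0$, the next letters on the two sides do not form
a tight cell. So at least one of $h^s$, $h^r$ comes from an earlier stay at $w_0$,
and $M_+$ and $M_-$ have no common variable.

We show that these moves are the mutations of one cluster algebra, using a form
similar to that of \cite{GLS}. Treat the coordinates as real variables. Put
$(h\wedge h')=\sum_{s,r\in I}(\alpha_s^\vee,\alpha_r^\vee)\,dh^s\wedge dh'^r$ and
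\[
\Omega=\tfrac12\sum_a\pm(h_{a-1}\wedge h_a),
\]
with the sign $+$ for right steps and $-$ for left steps. Steps going up
contribute zero. Define the columns of $B$ by
\[
\iota_{\partial/\partial a_k}\Omega
=\tfrac12(\alpha^\vee,\alpha^\vee)\sum_lb_{lk}\,da_l,
\]
where $\alpha$ is the simple root of the $k$-th stay. The last two coordinates,
which determine $n$, are frozen.

When the right word is read first, the column of a coordinate is
$\pm\bigl(a^+-a^-+\alpha_s(\alpha_r^\vee)(b^+-b^-)\bigr)$. Here $a^\pm$ are the next and
the previous values of the same coefficient, and $b^\pm$ are the values of the
other coefficient after and before it. So $B$ is integral, with symmetrizers $d$.
It is an exchange matrix of the kind introduced in \cite{BFZ}.

The moves which permute coordinates preserve $\Omega$. If at least one of the two
letters goes up, this follows from $W$-invariance of the scalar product and from
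$(s(h),\alpha_s^\vee)=-(h,\alpha_s^\vee)$. If both stay, it follows by expanding
$h+k\alpha_s^\vee+l\alpha_r^\vee$. In a tight cell at $w_0$, the column of $e$ is
$M_+-M_-$ and that of $e'$ is its negative. The two forms differ by
\[
\pm\tfrac12\bigl((h+h')\wedge(e+e'-M_+)\alpha_s^\vee\bigr),
\]
which vanishes under the substitution $e+e'=M_+$. So $B$ changes by matrix
mutation, and the move is the finite mutation.

It remains to see that this sequence of mutations is periodic. Let $U$ be the
negative unipotent subgroup of the rank two subgroup of $G$, and let $\dot s$ be the
image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Take two
generic elements of $U\dot w_0U$. Factor each of them, along either reduced word,
into elements of the sets $U\dot sU$. Each subproduct lies in a unique double coset
$Uh\dot wU$, with $h$ in the complex torus.

This gives the above coordinates with values in $\CC^*$. When one word is read
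first they are algebraically independent, and they do not depend on the
factorization of that word. They obey the multiplicative form of the same rules.
In a tight cell at $w_0$ the computation takes place in $SL_2$. There the upper
right entries of the products of the matrices
$\left(\begin{smallmatrix}0&1\\-1&z_a\end{smallmatrix}\right)$ over $12$, $23$ and
$123$ are $z_2$, $z_3$ and $z_2z_3-1$. After moving $h$ to the left, this is the
exchange relation
\[
ee'=h^sh'^s+(h^r)^{-\alpha_s(\alpha_r^\vee)}.
\]
The loop returns to the same functions of the two group elements. So the sequence
is periodic.

By Theorem~\ref{thm:generic}, $\Theta$ vanishes on the vectors of $\CC[A^m]$ which
are regular at each step. Each regularity condition has codimension at most
$\nu^{m-1}$. So the projection onto $\ker\Theta$ has trace at least
$\delta^m\nu^m(1-4m^2/\nu)$. The trace of the identity is $\delta^{2m}$, and
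$\nu/\delta=1-\delta^{-2}$. The estimate follows.
\end{proof}

\section{Simple Lie groups and fusion categories}\label{sec:4}

\subsection{From generic to exact}
For a word $x$, let $\cE_x\colon\End(x\cdot M)\to\End(M)$ be the normalized left
partial trace, defined letter by letter with the duality of $\cN_s$. It is positive
and unital, and it commutes with the right action. It is also the trace preserving
conditional expectation onto $x\cdot\End(M)$. Hence it is invariant under unitary
natural isomorphisms between the functors of left multiplication.

For a morphism $\varphi$ with source $\Delta_i\cdot M$ put
\[
|\varphi|=\|\cE_{\Delta_i}(\varphi^*\varphi)\|^{1/2}.
\]
This norm does not change when $\varphi$ is multiplied by a unitary on the left, or
by $\Delta_i\cdot(\text{a unitary})$ on the right. It does not change under the
right action, and on direct sums it is the maximum. Since $[\Delta_1]$ is simple,
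Proposition~\ref{prop:generic} says that
\begin{equation}\label{small}
|\Theta|\le C_2\|\Theta\|/\sqrt\nu .
\end{equation}

Represent each simple object as $[y]$, where $y$ is a reduced word followed by an
element of $T$, using $\Delta_1$ for $w_0$. Define a unitary natural transformation
$f^\natural$ from $\Delta_1\cdot(-)$ to $\Delta_2\cdot(-)$ by
$f^\natural_{[y]}=f\cdot y$ for these words.

\begin{lemma}\label{le:D}
For any word $y$ with at most $k$ letters from $I$,
\[
|f\cdot y-f^\natural_{[y]}|\le2k|\Theta|,\qquad
|f^{-1}\cdot y-(f^\natural_{[y]})^{-1}|\le2k|\Theta| .
\]
\end{lemma}
\begin{proof}
Decompose $[y]$ into the chosen simple objects by reading $y$ from left to right,
keeping elements of $T$ on the right. This uses unitaries from the categories
$\cN_s$, and at most $2k$ further steps. Each further step is a direct sum of
identities and of maps $f^{\pm1}\cdot z$. The transformation $f^\natural$ commutes
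with all steps, and $f\cdot(-)$ commutes with those of the first kind. Its
commutator with $f\cdot z$ is $\Theta\cdot z$. Its commutator with $f^{-1}\cdot z$ is
$-\bigl((\Delta_2\cdot f^{-1})\Theta(\Delta_1\cdot f^{-1})\bigr)\cdot z$. Both have
norm $|\Theta|$, which gives the first inequality. The second follows by
multiplying by $f^{-1}\cdot y$ on the left and by $(f^\natural)^{-1}$ on the right.
\end{proof}

A \emph{field} over an object $M$ is a choice of reduced words $x_w$, $w\in W_I$,
and of operators $b_w\in\End(x_w\cdot M)$. It acts on $h\cdot x_w\cdot M$ by
$h\cdot b_w$. Its average is
\[
\bar\cE(b)=\sum_w\delta^{2\ell(w)}\cE_{x_w}(b_w)\in\End(M).
\]
Changing the word of $w_0$ by $f^\natural$ does not change the average. If this word
ends in $s$, then $\cN_s$ decomposes each $x_w\cdot s\cdot M$ into objects
$h\cdot x_{w'}\cdot M$. So $b$ pulls back to a field $\tilde b$ over $s\cdot M$.

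\begin{lemma}\label{le:avg}
We have $\bar\cE(\tilde b)=s\cdot\bar\cE(b)$.
\end{lemma}
\begin{proof}
In a module over a unitary fusion category, take operators $b_z\in\End(z\cdot M)$
for the simple objects $z$, and extend them naturally to all objects. Frobenius
reciprocity gives the handle slide identity
\[
\sum_y(\dim y)^2\cE_y(b_{y\otimes x})=x\cdot\sum_z(\dim z)^2\cE_z(b_z).
\]
For each pair $w<ws$, apply it to $\cN_s$ with $x=X$,
$b_h=h\cdot\cE_{x_w}(b_w)$ and $b_{hX}=h\cdot\cE_{x_w}(b_{ws})$. Divide by $|T|$,
multiply by $\delta^{2\ell(w)}$, and sum over the pairs.
\end{proof}

\begin{proposition}\label{prop:exact}
If $\nu$ exceeds an absolute constant, then $\Theta=0$, and $f^\natural$ commutes
with the right actions on $\cM_I$.
\end{proposition}
\begin{proof}
We put an auxiliary factor $\Delta_1$ on the left and average over it. It plays the
role of the auxiliary generic point in Weil's argument.

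Let $y$ be $\Delta_1$ or $\Delta_2$. Decompose $[\Delta_1\Delta_jy]$ into objects
$h\cdot[x_wy]$ by absorbing the letters of $\Delta_j$ into the prefix one at a time,
now keeping elements of $T$ on the left. Before each letter, change the word of
$w_0$ if necessary. At the end, change it back to $\Delta_1$. There are at most
$m+1$ such changes, and each can be made in two ways. Using $h\cdot f^{\pm1}\cdot z$
throughout, where $z$ is the remaining word, gives a unitary $U_j\cdot y$, with $U_j$
independent of $y$. Using $h\cdot(f^\natural_{[z]})^{\pm1}$ throughout gives the
value $U_j^\natural$ at $[y]$ of a natural transformation.

Replace the changes one at a time. Then $U_j\cdot y-U_j^\natural$ is a sum of at most
$m+1$ terms $U'DU''$. Here $U'$ is unitary, $U''$ is an initial part of
$U_j^\natural$, and $D$ is the difference between the two versions of one change. The
operator $D^*D$ is a positive field $b$ supported at $w_0$. By Lemma~\ref{le:D},
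\[
\|\bar\cE(b)\|\le\delta^{2m}(4m|\Theta|)^2 .
\]
The operator $U''^*D^*DU''$ is the component at $w_0$ of a positive field obtained
from $b$ by pull-backs and by changes of word through $f^\natural$.
Lemma~\ref{le:avg} therefore gives $|DU''|\le4m|\Theta|$. Thus
\begin{equation}\label{UU}
|U_j\cdot y-U_j^\natural|\le C_3|\Theta| .
\end{equation}

The unitary $R=U_2(\Delta_1\cdot f)U_1^{-1}$ acts between direct sums of the objects
$h\cdot[x_w]$. These are simple and pairwise nonisomorphic, so $R$ is a matrix of
scalars. Hence $R\cdot y$ is natural in $[y]$, and so is
\[
\Xi=(U_2^\natural)^{-1}(R\cdot y)U_1^\natural\colon
[\Delta_1\Delta_1y]\to[\Delta_1\Delta_2y].
\]
We have
\[
U_2^\natural(\Delta_1\cdot f\cdot y-\Xi)
=(U_2^\natural-U_2\cdot y)(\Delta_1\cdot f\cdot y)
+(R\cdot y)(U_1\cdot y-U_1^\natural).
\]
So $|\Delta_1\cdot f\cdot y-\Xi|\le2C_3|\Theta|$ by \eqref{UU}. Now
\[
\Delta_1\cdot\Theta=(\Delta_1\Delta_2\cdot f)(\Delta_1\cdot f\cdot\Delta_1)
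-(\Delta_1\cdot f\cdot\Delta_2)(\Delta_1\Delta_1\cdot f).
\]
If the two factors $\Delta_1\cdot f\cdot y$ are replaced by $\Xi$, this expression
vanishes by naturality. Since $\cE_{\Delta_1}(\Delta_1\cdot a)=a$, we obtain from
\eqref{small}
\[
\|\Theta\|=|\Delta_1\cdot\Theta|\le4C_3|\Theta|\le4C_2C_3\|\Theta\|/\sqrt\nu .
\]
So $\Theta=0$ for large $\nu$. Lemma~\ref{le:D} then gives
$f^\natural_{[y]}=f\cdot y$ for every word $y$. Therefore
$f^\natural_{[y]\cdot z}=f^\natural_{[y]}\cdot z$ for all words $y$ and $z$, which is
the last assertion.
\end{proof}

\subsection{The categories}
We can now prove the result announced in the Introduction.

\begin{theorem}\label{thm:main}
There is a constant $\nu_0$ with the following property. For every complex simple
Lie group $G$ and every multiple $\nu\ge\nu_0$ of $96$, there exists a unitary
fusion category $\mathcal C(G,\nu)$ with simple objects $X_n$, $n\in T\rtimes W$,
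and fusion rules \eqref{fusion}. The dimensions are
\[
\dim X_{hw}=\delta^{\ell(w)},\qquad
\dim\mathcal C(G,\nu)=\nu^{\operatorname{rank}G}\sum_{w\in W}\delta^{2\ell(w)} .
\]
\end{theorem}
\begin{proof}
Let $\mathcal D$ be the $C^*$-tensor category of $*$-functors $\cM\to\cM$ equipped
with a unitary right $\cN_r$-module structure for each simple reflection $r$. Its
morphisms are the natural transformations which respect all these structures.
Evaluation at $1$ is a faithful functor $\mathcal D\to\cM$, because $1$ generates
$\cM$ under the right actions. The left actions give unitary tensor functors
$\cN_s\to\mathcal D$, which agree on $T$. Let $X_h$ and $X_s$ be the images of $h$
and $X$.

We check that the $X_s$ satisfy the braid relations in $\mathcal D$. Fix a pair
$I$. As a left module over $\cN_s$, $s\in I$, the category $\cM$ is the sum of the
copies $\cM_Iw$ of $\cM_I$, where $w$ is minimal in $W_Iw$. Define $f^\natural$ on
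each copy. Let $r$ be any simple reflection. By Deodhar's lemma there are two
cases.

In the first case $wr=r'w$ with $r'\in I$. Then $w\alpha_r=\alpha_{r'}$, and by
construction the right action of $\cN_r$ on $\cM_Iw$ is that of $\cN_{r'}$ on
$\cM_I$, with the same commutation isomorphisms. So $f^\natural$ commutes with it by
Proposition~\ref{prop:exact}.

In the second case $wr$ is minimal in another coset, and we may assume $wr>w$. All
the blocks involved are free, and
\[
\cM_Iw\oplus\cM_Iwr=\cM_I\boxtimes_T\cN_{w\alpha_r}.
\]
Since $f^\natural$ commutes with the right action of $T$, it commutes with $\cN_r$.
Thus $f^\natural$ is an isomorphism in $\mathcal D$.

By Matsumoto's theorem, the product $X_{hw}$ of $X_h$ and of the $X_s$ along a
reduced word of $w$ does not depend on the word, up to isomorphism. Its value at $1$
is the simple object $hw$. So the $X_{hw}$ are simple and pairwise nonisomorphic.
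The rules \eqref{fusion} follow from those of the $\cN_s$. They show that the finite
direct sums of the $X_{hw}$ form a tensor subcategory. It is rigid, since its
generators are. This is $\mathcal C(G,\nu)$, and the dimensions follow from
$\dim X_s=\delta$.
\end{proof}

\begin{corollary}
Each complex simple Lie group gives an infinite family of unitary
three-dimensional topological field theories, and so of finite dimensional unitary
representations of the mapping class groups of surfaces. The value of the theory on
the three-sphere is
$\bigl(\nu^{\operatorname{rank}G}\sum_w\delta^{2\ell(w)}\bigr)^{-1}$.
\end{corollary}
\begin{proof}
Apply the state sum construction of \cite{TV,BW} to $\mathcal C(G,\nu)$.
\end{proof}

\begin{example}
For $G=Sp(4,\CC)$ there are $8\nu^2$ simple objects, and the global dimension is
$\nu^2(1+\eps)^2(1+\eps^2)$. For $G_2$ there are $12\nu^2$ simple objects, and the
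global dimension is $\nu^2(1+\eps)^2(1+\eps^2+\eps^4)$. The part of the Grothendieck
algebra which is invariant under $T$ on both sides is the Iwahori--Hecke algebra
with parameter $\eps$. For an integer parameter this is the algebra of a generalized
quadrangle, respectively hexagon. Here the parameter is irrational, and the
categories are not weakly integral.
\end{example}

\begin{remark}
The proof of Proposition~\ref{prop:generic} shows how these solutions are related to
birational ones. The same coordinates take values in $\CC^*$ or in $\ZZ/\nu$, and the
kernel $K$ replaces the graph of the exchange relation. The vectors involving $C$
supply the Bruhat cells on which a birational map is undefined.
\end{remark}

We have not tried to make $\nu_0$ small, and we have not computed the Drinfeld
centres of $\mathcal C(G,\nu)$. The divisibility of $\nu$ by $96$ serves to give the
three lattices $L_d$ one and the same Gaussian. It is natural to expect similar
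categories for other real quadratic units which preserve the required isogeny, but
we do not prove this.

\begin{thebibliography}{GHKK}
\bibitem[BW]{BW} J. Barrett, B. Westbury, \emph{Invariants of piecewise-linear
3-manifolds}, Trans. Amer. Math. Soc. 348 (1996).
\bibitem[BFZ]{BFZ} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras
III}, Duke Math. J. 126 (2005).
\bibitem[BZ]{BZ} A. Berenstein, A. Zelevinsky, \emph{Quantum cluster algebras}, Adv.
Math. 195 (2005).
\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{The quantum dilogarithm and
representations of quantum cluster varieties}, Invent. Math. 175 (2009).
\bibitem[GLS]{GLS} P. Galashin, T. Lam, M. Sherman-Bennett, \emph{Braid variety
cluster structures, II: general type}, arXiv:2301.07268.
\bibitem[GSY]{GSY} T. Gannon, A. Schopieray, H. Yadav, \emph{On Haagerup--Izumi fusion
categories}, arXiv:2609.25185.
\bibitem[GRW]{GRW} S. Garoufalidis, D. Radchenko, C. Wheeler, \emph{Real quadratic
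fields and finite quantum dilogarithms II: traces of quantum modular cocycles},
arXiv:2611.12257.
\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, \emph{Canonical
bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).
\bibitem[HL]{HL} H. He, Z. Liu, \emph{Coxeter rigidity and ADE classification of
Fibonacci-generated tensor categories}, arXiv:2610.41811.
\bibitem[Hu]{Hu} T.-C. Huang, \emph{Cyclic Haagerup--Izumi fusion categories at every
odd order}, preprint, 2026.
\bibitem[Iz]{Iz} M. Izumi, \emph{The structure of sectors associated with
Longo--Rehren inclusions II}, Rev. Math. Phys. 13 (2001).
\bibitem[IMP]{IMP} M. Izumi, S. Morrison, D. Penneys, \emph{Fusion categories between
$\mathcal C\boxtimes\mathcal D$ and $\mathcal C*\mathcal D$}, arXiv:1308.5723.
\bibitem[KN]{KN} R. Kashaev, T. Nakanishi, \emph{Classical and quantum dilogarithm
identities}, SIGMA 7 (2011).
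\bibitem[KR]{KR} R. Kashaev, N. Reshetikhin, \emph{Symmetrically factorizable groups
and set-theoretical solutions of the pentagon equation}, arXiv preprint, 2001.
\bibitem[Liu]{Liu} Z. Liu, \emph{Composed inclusions of $A_3$ and $A_4$ subfactors},
arXiv:1308.5691.
\bibitem[ML]{ML} \emph{On modular data of Lie type}, arXiv:2612.51131.
\bibitem[Na]{Na} T. Nakanishi, \emph{Synchronicity phenomenon in cluster patterns},
J. London Math. Soc. 103 (2021).
\bibitem[Oc]{Oc} A. Ocneanu, \emph{Quantized groups, string algebras and Galois theory
for algebras}, London Math. Soc. Lecture Note Ser. 136 (1988).
\bibitem[RW]{RW} D. Radchenko, C. Wheeler, \emph{Real quadratic fields and finite
quantum dilogarithms I}, arXiv:2609.21892.
\bibitem[TV]{TV} V. Turaev, O. Viro, \emph{State sum invariants of 3-manifolds and
quantum $6j$-symbols}, Topology 31 (1992).
\bibitem[Yo]{Yo} T. Yokonuma, \emph{Sur la structure des anneaux de Hecke d'un groupe
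de Chevalley fini}, C. R. Acad. Sci. Paris 264 (1967).
\end{thebibliography}

\end{document}
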